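\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assump}{Assumption}
\theoremstyle{definition}
\newtheorem{construction}{Construction}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}

\title{Superlinear Lower Bounds on the Bits per Node\\ in Distributed Convex Optimization}
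\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many bits $n$ nodes must exchange to minimize the sum of their convex
functions on $\R^d$ to high accuracy. Up to logarithmic factors, averaging costs $nd$
bits and least squares costs $nd+d^2$ bits. In large networks, the known lower bounds
for randomized methods leave open that general convex optimization is equally cheap.

We show that it is not. If $d^{5/2}\le n\le\exp(d^{1/5})$, every randomized protocol
that minimizes a sum of $n$ convex $1$-Lipschitz functions on the unit ball to accuracy
$d^{-8}$ exchanges $\Omega(nd^{5/4}/\ln n)$ bits in the coordinator model. Up to a
further logarithm, the same bound holds on every point-to-point network. Nothing is
assumed about the quantizer, the update rule, the local computation, or the choice of
which nodes speak. We also prove a bound of $\widetilde\Omega(nd^{11/10})$ for
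approximately solving linear programs with $O(\ln d)$-bit coefficients and polynomially
bounded inner and outer radii. Hence neither problem has a protocol of cost
$\widetilde O(nd)+\mathrm{poly}(d)$. The proof hides a chain of constraints among the
nodes and shows that most links of the chain cost $\Omega(d)$ new bits per node to find.
\end{abstract}

\section{Introduction}

This paper is about the communication needed to solve
\begin{equation}\label{prob}
 \underset{x\in\cX}{\text{minimize}}\quad f(x)=\sum_{i=1}^n f_i(x),
\end{equation}
where $\cX$ is the Euclidean unit ball of $\R^d$ and the convex function $f_i$ is known
only to node $i$. The nodes talk over digital links, and one of them must output a point
$\hat x$ with $f(\hat x)\le\min_{\cX}f+\varepsilon$.

Doan, Maguluri and Romberg \cite{DMR} showed that finite bandwidth need not slow down
the distributed subgradient method. With a quantizer whose range shrinks with the
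stepsize, logarithmically many bits per coordinate per iteration preserve the
unquantized rates. One iteration is then about as cheap as sending one vector. This
leaves the question of the total. How many vectors' worth of bits must a typical node
exchange, when we are free to design the whole method?

A polylogarithmic number suffices for averaging. In a large network it also suffices for
least squares \cite{GLPSWY}, because a random sample of the data gives a preconditioner.
One may hope to do the same for \eqref{prob}: let a few sampled nodes do the expensive
work, and consult the others only a few times. We prove that this is impossible.

\subsection{Main Contribution}

Our main result (Theorem~\ref{thm:convex}) concerns $1$-Lipschitz functions, accuracy
$\varepsilon=d^{-8}$, and $d^{5/2}\le n\le\exp(d^{1/5})$. Every protocol in the
coordinator model that succeeds with probability $2/3$ satisfies
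\[
 \text{total number of bits}\ \gtrsim\ \frac{n\,d^{5/4}}{\ln n}.
\]
Convex optimization is therefore polynomially more expensive than averaging and least
squares, even when $n$ is an arbitrarily large power of $d$. The bound carries over to
every network topology, including the complete graph (Corollary~\ref{cor:network}). It
covers quantized subgradient, primal-dual and Newton-type methods, client sampling and
event-triggered communication. In the hard instances, all nodes but one hold an
absolute-loss regression objective with at most $d$ data points.

Our second result (Theorem~\ref{thm:lp}) treats linear programs with at most $2d$
inequalities per node, short coefficients, and polynomially bounded inner and outer
radii. There we obtain
\[
 \text{total number of bits}\ \gtrsim\ \frac{n\,d^{11/10}}{(\ln n)^{2/5}}.
\]
As far as we know, these are the first randomized lower bounds for either problem, at
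inverse polynomial accuracy, in which $n$ is multiplied by a power of $d$ larger than
one. They do not match the known upper bounds, and we do not claim that the exponents
are optimal.

\subsection{Related Work}

The bit complexity of \eqref{prob} was introduced by Tsitsiklis and Luo \cite{TL}, who
proved a lower bound of order $d\ln(1/\varepsilon)$ for two nodes. Korhonen and Alistarh
\cite{KA} proved a lower bound of $nd$ times a logarithm for randomized protocols with
$n$ nodes. Their hard instances are averaging problems, so that approach cannot give
more than $\widetilde O(nd)$. Cutting-plane methods solve general convex problems with
$\widetilde O(nd^2)$ bits \cite{TL,VWW}.

The closest works are those of Vempala, Wang and Woodruff \cite{VWW} and Ghadiri et al.\
\cite{GLPSWY}. For linear systems with short coefficients, \cite{VWW} shows that
deterministic protocols need $\widetilde\Theta(nd^2)$ bits while randomized ones need
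only $\widetilde\Theta(nd+d^2)$. So randomization can remove a full factor of $d$ per
node. That paper asks whether linear programming is harder than solving linear systems,
and separates the two in their dependence on the length of the coefficients. Ghadiri et
al.\ extend the separation to polynomially many constraints, through a lower bound for
approximating inner products. They also give protocols of cost $\widetilde O(nd+d^2)$
for high-accuracy least squares and $\widetilde O(nd^{3/2}+d^2)$ for linear programs in
standard form, both on polynomially conditioned inputs. In the randomized lower bounds
of both papers, the term that grows with $n$ is linear in $d$.

A bound of $\Omega(nd^2)$ is known for regression when the data matrix is the
\emph{sum} of the nodes' matrices \cite{LLW}. In that model the objective is not a sum
of local convex functions. The round lower bounds in \cite{AS,SBBLM} restrict the form
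of the iterates and do not count bits.

We use several ideas from earlier work. The chain of constraints follows Nemirovski
\cite{Nem}, and finding it is a form of pointer chasing \cite{NW}. Isolating one random
link is the symmetrization of Phillips, Verbin and Zhang \cite{PVZ}. Bounding Fisher
information by message length is due to Barnes, Han and \"Ozg\"ur \cite{BHO}.
Lemma~\ref{lem:pin} is a variant of the pinning argument of \cite{Mon,RT}. The last
step in the proof of Lemma~\ref{lem:two} is the Pythagorean property of Bar-Yossef,
Jayram, Kumar and Sivakumar \cite{BJKS}. The new parts are the masked construction, a
two-party bound that survives a much longer preceding conversation
(Lemma~\ref{lem:two}), and the argument that adds this bound up along the chain.

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean or Frobenius norm, $\|\cdot\|_\op$ for the
operator norm, and $e_s$ for the standard basis vectors. For a set $S$, $X_S$ denotes
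the entries of a vector $X$, or the rows of a matrix $X$, indexed by $S$. A standard
Gaussian matrix has independent $N(0,1)$ entries. Entropy $H$, mutual information $I$
and relative entropy are in nats. The letters $C,c$ denote positive absolute constants
that may change from line to line, and $C$ never depends on the parameter $\delta$
introduced below. The notation $\widetilde O,\widetilde\Omega,\widetilde\Theta$ hides
powers of $\ln(nd/\varepsilon)$. Throughout, $d$ is sufficiently large and all maps are
measurable.

\section{Distributed Methods under Finite Bandwidth}\label{sec:model}

We work in the coordinator model. There are $n$ nodes with inputs and a coordinator
without input, and all share a random string. In each \emph{step}, the coordinator
chooses a node, sends it one bit, and receives one bit in reply. The coordinator's
choices may depend on the whole transcript so far. A node's reply may depend on its
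input and on the history of its own link. The output is any function of the transcript,
the random string and the input of node~$1$. The \emph{cost} of a protocol is its
maximum number of steps, which equals the usual bit complexity up to a constant factor.

The rest of this section builds the hard distribution.

\subsection{Parameters and Codebooks}

Let $\delta>0$ be a sufficiently small absolute constant, and let the integer $T$ be the
length of the chain. Put
\begin{gather*}
 L=\ln n,\qquad p=2\lfloor d/4\rfloor,\qquad m=\lfloor\delta p/L\rfloor,\qquad
 \Lambda=10^3\sqrt{pT^3L},\\
 \ell=\lceil T^4L^4/\delta^5\rceil,\qquad N=\lceil16\,\ell\,T^5/\delta^3\rceil .
\end{gather*}

\begin{assump}\label{as:par}
We have $d\le n\le\exp(d^{1/5})$, $T\ge1/\delta$, $\ell\le p$ and $TN\le n/4$.
\end{assump}

There are $T$ disjoint layers of $N$ \emph{labels} each. Every label $a$ has a publicly
known unit vector $z_a\in\R^p$, its codeword. Below, $C_0\ge1$ is the absolute constant
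provided by Lemma~\ref{lem:code}.

\begin{assump}\label{as:code}
Distinct labels satisfy $|\ip{z_a}{z_b}|\le1/(100T^2)$. Every set $S$ of at most $\ell$
labels satisfies $\|\sum_{a\in S}z_az_a^\top\|_\op\le C_0L$.
\end{assump}

\subsection{A Hidden Chain of Masked Constraints}

\begin{construction}\label{con}
All random choices below are independent.
\begin{enumerate}
\item \textbf{Configuration.} For every label $a$ outside the last layer, choose a
uniform successor $\pi(a)$ in the next layer, a uniform row $r(a)\in\{1,\dots,m\}$, and
a switch $h(a)\in\{0,1\}$ with $\Pp(h(a)=0)=q:=\delta/T$. Assign these labels to
\emph{holders} $\iota(a)\in\{2,\dots,n\}$ by a uniformly random injection.
\item \textbf{Node $1$} receives $M\in\R^{p\times p}$ with independent $N(0,p^2)$
entries.
\item \textbf{Node $i\ge2$.} Draw standard Gaussian matrices $U_i\in\R^{p\times m}$,
$\Xi_i,\Xi_i'\in\R^{p\times p}$ and $E_i\in\R^{m\times p}$, and put
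$M_i=M+\Xi_i+\Xi_i'$. The node receives only $U_i$ and
\[
 G_i=U_i^\top M_i+\sqrt p\,E_i
     +\Lambda\sum_{a:\,\iota(a)=i}h(a)\,e_{r(a)}\,(z_a-z_{\pi(a)})^\top .
\]
The sum has at most one term, which we call the \emph{plant}.
\end{enumerate}
\end{construction}

Fix a label $a_1$ in the first layer and let $a_{j+1}=\pi(a_j)$. We call
$a_1,\dots,a_T$ the \emph{chain}. Define the events
\[
 \cH_k=\{h(a_1)=\dots=h(a_{k-1})=1,\ h(a_k)=0\}\quad(k<T),\qquad
 \cH_T=\{h(a_1)=\dots=h(a_{T-1})=1\},
\]
and write $\Pp_k=\Pp(\,\cdot\mid\cH_k)$. The hard distribution is $\Pp_T$. Let $F_i$ be
the event that node $i$ holds no label.

The data of node $i\ge2$ define $m$ linear forms in $(y,w)\in\R^p\times\R^p$,
\[
 c_{ir}(y,w)=\Lambda^{-1}\big(G_iy-U_i^\top w\big)_r .
\]
Node $i$ will impose $c_{ir}\le0.05/T$. Node $1$ will impose $w=My$ and require
$\ip{z_{a_1}}{y}$ to be close to one. On the subspace $w=My$ the large mask $U_i^\top M$
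cancels, and most constraints reduce to harmless noise. A planted constraint says that
$\ip{z_{\pi(a)}}{y}$ is almost as large as $\ip{z_a}{y}$. A feasible point therefore
reveals the end of the chain.

\section{Main Results}

We show that any protocol needs $\Omega(npT)$ steps to locate $a_T$. The two theorems
then follow from two choices of codebook, which allow $T\approx d^{1/4}$ and
$T\approx d^{1/10}$.

The analysis has three steps. First, we show that a nearly feasible point gives a short
list of labels containing $a_T$. Second, we study the link of a single node. Suppose
that the link has carried about $Tp$ bits while a direction $z$ was still unpredictable.
Then $\delta p$ further bits cannot detect a plant in direction $z$. Third, we divide
the run into epochs of about $\delta^2np$ steps and show that, for most $k$, the label
$a_{k+1}$ stays unpredictable at least one epoch longer than $a_k$.

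Informally, the exponent arises as follows. Each constraint has slack $1/T$ and the
solution has norm $\sqrt T$, so a plant must be $T^{3/2}$ times as large as the noise in
one coordinate. Our two-party bound hides plants up to $\sqrt{p/T}$ times the noise.
These requirements meet at $T\approx p^{1/4}$.

\subsection{Preliminaries}\label{sec:prelim}

Assumption~\ref{as:par} is in force throughout this subsection, and so is
Assumption~\ref{as:code} after the first lemma. The proofs are in
Appendix~\ref{sec:proofs}.

\begin{lemma}\label{lem:code}
For a suitable absolute constant $C_0$, a codebook satisfying Assumption~\ref{as:code}
exists.
\end{lemma}

The next lemma describes the constraints. Let $y^*=\sum_{j=1}^Tz_{a_j}$ and
$\cL(y)=\{a:\ip{z_a}{y}\ge1/2\}$.

\begin{lemma}\label{lem:geo}
If $\|y\|\le2T$, then $|\cL(y)|<\ell$. Moreover, with $\Pp_T$-probability $1-o(1)$ as
$d\to\infty$, the following hold.
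\begin{enumerate}
\item[(a)] $\|M\|_\op\le3p^{3/2}$, and every form $c_{ir}$ has norm at most $p^3$.
\item[(b)] $\|y^*\|^2\le2T$, $\ip{z_{a_1}}{y^*}\ge0.99$, and
$c_{ir}(y^*,My^*)\le0.03/T$ for all $i,r$.
\item[(c)] Suppose that $y\in2T\conv\{\pm z_a,\pm e_s\}$, $\ip{z_{a_1}}{y}\ge0.8$,
$\|w-My\|\le1$, and $c_{ir}(y,w)\le0.1/T$ for all $i,r$. Then $a_T\in\cL(y)$.
\end{enumerate}
\end{lemma}

We turn to a single link, which we view as a two-party problem. Alice's input $\cA$
consists of $M$, distributed as in Construction~\ref{con}, and arbitrary further data.
It determines a nonzero vector $\varphi\in\R^p$ from a fixed set of at most $n^2$
vectors. Put $z=\varphi/\|\varphi\|$. Let $U,\Xi,\Xi',E$ be independent standard
Gaussian matrices of the sizes above, independent of $\cA$, and put
\[
 M'=M+\Xi+\Xi',\qquad G=U^\top M'+\sqrt p\,E .
\]
Bob's input is $(U,G)$ in experiment $0$, and $(U,G+e_r\varphi^\top)$ in experiment
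$r\in\{1,\dots,m\}$. In the following lemma, $Y$ plays the role of the conversation
held before $z$ became predictable.

\begin{lemma}\label{lem:two}
Let $\tau$ be the transcript of a deterministic two-party protocol of bounded length.
Suppose that there are a finitely valued random variable $Y$ and an event $\cE$, both
determined by $(\cA,M',\tau)$, and a number $\theta\ge L/p$, such that in
experiment~$0$
\begin{gather}
 H(Y)\le Tp/2,\qquad H(\tau\mid Y)\le\delta p,\label{two:ent}\\
 \Pp(\cE)\ge1-\delta,\qquad
 \big\|\E[\one_\cE\,zz^\top\mid M,M',Y]\big\|_\op\le\theta,\qquad
 \|\varphi\|^2\le\frac{\delta^3m}{\theta TL}.\label{two:spread}
\end{gather}
Let $D_r$ be the total variation distance between the laws of $(\cA,\tau)$ in
experiments $0$ and $r$. Then $\frac1m\sum_{r=1}^mD_r\le C\sqrt\delta$.
\end{lemma}

We now return to $n$ nodes. Put
\[
 J=\lfloor\delta^2np/10\rfloor,\qquad \bar t=\lfloor T/4\rfloor .
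\]
Fix a deterministic protocol for the data of Construction~\ref{con} with at most
$\bar tJ$ steps, and pad it to exactly $\bar t$ \emph{epochs} of $J$ steps. Let $\Pi_t$
be the transcript of the first $t$ epochs.

Given $M$ and the configuration, the data of nodes $2,\dots,n$ are independent. Hence
the conditional probability of a value of $\Pi_t$ has the form
\begin{equation}\label{product}
 \one\{\text{the coordinator and node $1$ act as recorded}\}\ \prod_{i=2}^n
 \Pp(\text{node $i$ replies as recorded}\mid M,\text{configuration}).
\end{equation}
For $j<T$, let $b_j^1(t)$ and $b_j^0(t)$ be the factor of node $\iota(a_j)$, computed
with $h(a_j)$ set to $1$ and to $0$ respectively. We say that pointer $j$ is
\emph{exposed} at $t$ if $b_j^1(t)>2b_j^0(t)$. For $k\ge2$, the label $a_k$ is
\emph{fresh} at $t$ if some pointer $j<k$ is not exposed at $t$. Let $\sigma_k$ be the
first $t\le\bar t$ at which $a_k$ is not fresh, with $\sigma_k=\bar t+1$ if there is
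none. Then $1\le\sigma_2\le\dots\le\sigma_T$.

The first of the remaining lemmas says that a fresh label cannot be guessed.

\begin{lemma}\label{lem:fresh}
Let $2\le k\le T$ and $i\ge2$. For $0\le t\le\bar t$, let $\cL_t$ be a set of at most
$\ell$ labels determined by $(M,M_i,\Pi_t)$. Then
\[
 \Pp_k\big(\text{for some $t$, $a_k$ is fresh at $t$ and $a_k\in\cL_t$}\ \big|\ F_i\big)
 \le\delta .
\]
\end{lemma}

Combining Lemmas~\ref{lem:two} and~\ref{lem:fresh}, we find that a pointer usually
costs an epoch.

\begin{lemma}\label{lem:epoch}
For $2\le k<T$ we have
$\Pp_T(\sigma_k\le\bar t\text{ and }\sigma_{k+1}=\sigma_k)\le C\sqrt\delta$.
\end{lemma}

Since there are far more pointers than epochs, the end of the chain stays hidden.

\begin{lemma}\label{lem:chain}
If $\cL$ is a set of at most $\ell$ labels determined by $(M,\Pi_{\bar t})$, then
$\Pp_T(a_T\in\cL)\le1/2$.
\end{lemma}

\subsection{Lower Bound for Convex Functions}

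From here on $\delta$ is fixed, and $c$ may depend on it. For general convex functions
we can use a random codebook, because node $1$ can confine $y$ to the convex hull of the
scaled codewords.

\begin{theorem}\label{thm:convex}
There are absolute constants $c>0$ and $d_0$ with the following property. Let
$d\ge d_0$ and $d^{5/2}\le n\le\exp(d^{1/5})$. Suppose that a randomized protocol, for
all convex $1$-Lipschitz functions $f_1,\dots,f_n$ on $\R^d$, outputs with probability
at least $2/3$ a point $\hat x\in\cX$ with $f(\hat x)\le\min_{\cX}f+d^{-8}$. Then its
cost is at least
\[
 c\,\frac{n\,d^{5/4}}{\ln n}.
\]
\end{theorem}

\begin{proof}
Take $T=\lfloor\delta^2p^{1/4}/L\rfloor$. Then $T\ge cd^{1/20}\ge1/\delta$ and
$\ell\le\delta^3p+1\le p$. Also $TN\le17\ell T^6/\delta^3\le p^{5/2}\le n/4$. So
Assumption~\ref{as:par} holds, and we take a codebook from Lemma~\ref{lem:code}.

We use the first $2p$ coordinates of $\R^d$. The forms $c_{ir}$ ignore the others, and
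the others are zero on the nonempty compact convex set
\[
 \cC=\big\{p^{-3}(y,My):\ y\in T\conv\{z_a\},\ \ip{z_{a_1}}{y}\ge0.9\big\}.
\]
Draw the data from $\Pp_T$ and define
\begin{equation}\label{hardf}
 f_1(x)=\operatorname{dist}(x,\cC),\qquad
 f_i(x)=p^{-7}\sum_{r=1}^m\big(c_{ir}(p^3x)-0.05/T\big)_+\quad(i\ge2).
\end{equation}
A node that has a form of norm larger than $p^3$ uses $f_i=0$ instead. All these
functions are convex, nonnegative and $1$-Lipschitz, and each depends only on the data
of its node.

Suppose that the cost is at most $\bar tJ$. By averaging, we can fix the random string
so that the resulting deterministic protocol succeeds with $\Pp_T$-probability at least
$2/3$. Let $p^{-3}(\hat y,M\hat y)$ be the projection of its output $\hat x$ onto $\cC$.
Then $\hat y$ is determined by $(M,\Pi_{\bar t})$, and $|\cL(\hat y)|<\ell$ by
Lemma~\ref{lem:geo}.

Assume that the protocol succeeds and that (a)--(c) of Lemma~\ref{lem:geo} hold. By (a)
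and (b), the point $p^{-3}(y^*,My^*)$ lies in $\cX$ and $f$ vanishes there. Hence
$f_i(\hat x)\le d^{-8}$ for every $i$. In particular, the projection moves $\hat x$ by
at most $d^{-8}$. It follows that for all $i,r$,
\[
 c_{ir}(\hat y,M\hat y)\le0.05/T+(p^7+p^6)\,d^{-8}\le0.1/T .
\]
By (c), $a_T\in\cL(\hat y)$. This happens with probability at least $2/3-o(1)$, which
contradicts Lemma~\ref{lem:chain}. The cost therefore exceeds
$\bar tJ\ge c\,npT\ge c\,nd^{5/4}/\ln n$.
\end{proof}

For $|u|\le b$ we have $2u_+=|u|+|u+b|-b$. So on $\cX$, up to additive constants, the
functions $f_2,\dots,f_n$ in \eqref{hardf} are absolute-loss regression objectives with
$2m\le d$ data points each.

The theorem extends to networks without a coordinator, even if the nodes can convey
information by staying silent. A message is charged once for each node that receives it.

\begin{corollary}\label{cor:network}
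Let $n$ and $d$ be as in Theorem~\ref{thm:convex}, and fix any communication graph on
the nodes. Suppose that a randomized synchronous algorithm runs for at most $\rho$
rounds, and that a designated node then outputs a point with the guarantee of the
theorem. Then the number of bits sent is, in the worst case, at least
\[
 \frac{c\,n\,d^{5/4}}{\ln n\,\ln(n\rho)}-n .
\]
\end{corollary}

\begin{proof}
Call the designated node $1$, and suppose that the algorithm sends at most $b$ bits. A
coordinator simulates it as follows. Each node reports the next round, if any, in which
it would transmit if it received nothing further. The coordinator advances to the
earliest such round, collects its messages, and delivers them with the sender's name and
the round number. The nodes that sent or received a message then update their reports.
This costs at most $C(b+n)\ln(n\rho)$ steps. Apply Theorem~\ref{thm:convex}.
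\end{proof}

\subsection{Lower Bound for Linear Programs}

The polytope $\cC$ may have exponentially many facets. To obtain an explicit linear
program we use standard basis vectors as codewords. Fewer labels are then available, so
the chain is shorter.

\begin{theorem}\label{thm:lp}
There are absolute constants $c>0$ and $d_0$ with the following property. Let
$d\ge d_0$ and $d\le n\le\exp(d^{1/5})$. Each node holds at most $2d$ linear
inequalities in $d$ variables, with $O(\ln d)$-bit rational coefficients. The feasible
set of all the inequalities is promised to contain a ball of radius $d^{-5}$ and to lie
in the ball of radius $d^3$ about the origin. Every randomized protocol that outputs,
with probability at least $2/3$, a point within distance $d^{-5}$ of the feasible set
has cost at least
\[
 c\,\frac{n\,d^{11/10}}{(\ln n)^{2/5}} .
\]
\end{theorem}

\begin{proof}
Take $T=\lfloor\delta(p/L^4)^{1/10}\rfloor$. Then $T\ge cd^{1/50}\ge1/\delta$ and
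\[
 \ell\le TN\le34\,T^{10}L^4/\delta^8\le p/2\le n/4 .
\]
So Assumption~\ref{as:par} holds, and distinct standard basis vectors of $\R^p$ form a
codebook satisfying Assumption~\ref{as:code}.

Draw the data from $\Pp_T$. Node $i\ge2$ holds the inequalities $c_{ir}(y,w)\le0.05/T$.
Node $1$ holds
\[
 \sum_sy_s\le T+1,\qquad \ip{z_{a_1}}{y}\ge0.9,\qquad
 y_s\ge-\frac1p,\qquad |(w-My)_s|\le\frac1p\qquad(1\le s\le p),
\]
and confines the at most three unused coordinates to $[-1,1]$. Each node rounds its
coefficients to the nearest multiple of $d^{-10}$.

Assume (a)--(c) of Lemma~\ref{lem:geo}. The rounded coefficients have $O(\ln d)$ bits.
Every feasible point has $\|y\|_1\le T+4$, and hence has norm at most $p^3$. On the ball
of radius $p^3+1$, rounding changes each inequality by at most $d^{-6}$. Moving a point
by $d^{-5}$ changes each inequality by at most $d^{-2}$. At $(y^*,My^*)$ every unrounded
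inequality has slack at least $1/p$, so the promise holds. The same estimates show that
every point within $d^{-5}$ of the feasible set satisfies the hypotheses of (c).

Suppose that the cost is at most $\bar tJ$. On inputs that violate the promise, stop the
protocol after that many steps. Fix the random string as before, and let $\hat y$ be the
$y$-part of the output. Take the list $\cL(\hat y)$ if $\|\hat y\|\le2T$, and the empty
list otherwise. It contains $a_T$ with probability at least $2/3-o(1)$, which
contradicts Lemma~\ref{lem:chain}. So the cost exceeds $\bar tJ\ge c\,npT$.
\end{proof}

\section{Concluding Remarks}

Adaptive quantization \cite{DMR} reduces the cost of one iteration to $\widetilde O(d)$
bits per link. We have shown that no method can do the same for an entire high-accuracy
run: on general convex problems, an average node must exchange
$\widetilde\Omega(d^{5/4})$ bits. The correct exponent remains open, both for convex
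functions and for linear programs. Our proof charges every receiver of a message, so it
does not apply to a shared broadcast channel. It also uses a small accuracy
$\varepsilon$, whose exponent we have not optimized. It would be interesting to know at
what accuracy the superlinear cost begins.

\appendix
\section{Proofs of Results in Section~\ref{sec:prelim}}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:code}}

Choose the codewords independently and uniformly from $\{\pm p^{-1/2}\}^p$. Since
$p\ge\ell\ge T^4L^4$, Hoeffding's inequality shows that a given pair violates the first
condition with probability at most $2e^{-cL^4}=o(n^{-2})$.

A $p\times\ell$ matrix of independent signs has operator norm at most
$C(\sqrt p+\sqrt\ell+u)$ with probability at least $1-2e^{-u^2}$
\cite[Theorem~4.4.5]{Ver}. Take $u^2=2pL$ and a union bound over the at most $n^p$ sets
of $\ell$ labels. This gives the second condition. \qed

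\subsection{Proof of Lemma~\ref{lem:geo}}

If $\cL(y)$ contained $\ell$ labels, Assumption~\ref{as:code} would give
$\ell/4\le C_0L\|y\|^2\le4C_0LT^2$. This is false by the choice of $\ell$.

Condition on the configuration, and put
$\xi_{ir}=\Lambda^{-1}\big((\Xi_i+\Xi_i')^\top U_ie_r+\sqrt p\,E_i^\top e_r\big)$. Then
\begin{equation}\label{form}
 c_{ir}(y,w)=\ip{\xi_{ir}}{y}+\Lambda^{-1}\ip{U_ie_r}{My-w}+\ip{z_a-z_{\pi(a)}}{y},
\end{equation}
where the last term is present only if $(i,r)=(\iota(a),r(a))$ for a label $a$ with
$h(a)=1$.

There are at most $n^2$ pairs $(i,r)$, and $L=o(p)$. So with probability $1-o(1)$ we
have $\|U_ie_r\|^2\le2p$ for all of them, and $\|M\|_\op\le3p^{3/2}$. Condition on such
matrices $U_i$. Each $\xi_{ir}$ is then a centered spherical Gaussian vector with
variance at most $5\cdot10^{-6}/(T^3L)$ per coordinate. With probability $1-o(1)$ all of
them have norm at most $\sqrt p$, and \eqref{form} gives (a).

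By Assumption~\ref{as:code}, $\ip{z_b}{y^*}$ is within $0.01/T$ of $1$ if $b$ is on the
chain, and within $0.01/T$ of $0$ otherwise. This gives the first two claims of (b). If
$a$ is on the chain then so is $\pi(a)$, so the last term of \eqref{form} is at most
$0.02/T$ at $y^*$. Let $\bar\xi$ be the sum of the vectors $\xi_{ir}$ in the rows of
$a_1,\dots,a_{T-1}$. These vectors are independent, because the holders are distinct.
Each of the numbers $\ip{\xi_{ir}}{y^*}$, $\ip{\bar\xi}{z_a}$ and $\ip{\bar\xi}{e_s}$ is
thus a centered Gaussian with variance at most $10^{-5}/(T^2L)$. It exceeds $0.01/T$ in
absolute value with probability at most $2n^{-5}$. With probability $1-o(1)$ none does,
and (b) follows.

Under the hypotheses of (c) we then have $|\ip{\bar\xi}{y}|\le0.02$. The middle term of
\eqref{form} is at most $\sqrt{2p}/\Lambda\le0.01/T$ in absolute value. Summing
\eqref{form} over the rows of the chain gives
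$\ip{z_{a_1}-z_{a_T}}{y}\le0.1+0.02+0.01$. Hence $\ip{z_{a_T}}{y}\ge0.67$. \qed

\subsection{Two Lemmas on Gaussian Posterior Means}

Let $R$ be a standard Gaussian matrix independent of $V$, and let $Y$ be finitely
valued. A distribution with mean $\mu$ has relative entropy at least $\|\mu\|^2/2$ with
respect to the standard Gaussian. Therefore
\begin{equation}\label{mean}
 \E\big\|\E[R\mid V,Y]\big\|^2\le2I(R;V,Y)\le2H(Y).
\end{equation}
The next lemma splits the posterior mean, after a short extra message $\zeta$, into a
part that does not see $\zeta$ and a part that is small.

\begin{lemma}\label{lem:pin}
Suppose that $H(Y)\le H_0$, and let $\zeta$ be finitely valued with $H(\zeta)\le h_0$,
where $0<h_0\le H_0$. On an extension of the probability space there are random matrices
$\Gamma,\Gamma'$ with
\[
 \E[R\mid V,Y,\zeta]=\E[\Gamma+\Gamma'\mid V,Y,\zeta],\qquad
 \E\|\Gamma\|^2\le6H_0,\qquad \E\|\Gamma'\|^2\le6h_0 .
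\]
Moreover, $\Gamma$ is a conditional expectation of $R$, and it is conditionally
independent of $\zeta$ given $(R,V,Y)$.
\end{lemma}

\begin{proof}
Let $k_0=\lceil H_0/h_0\rceil$. Take copies $\zeta_1,\dots,\zeta_{k_0}$ of $\zeta$ that
are conditionally independent given $(R,V,Y)$, and consider the martingale
$\Gamma_k=\E[R\mid V,Y,\zeta_1,\dots,\zeta_k]$. By \eqref{mean},
$\E\|\Gamma_{k_0}\|^2\le2(H_0+k_0h_0)\le6H_0$. Martingale increments are orthogonal, so
some $k$ satisfies $\E\|\Gamma_k-\Gamma_{k-1}\|^2\le6H_0/k_0\le6h_0$. Identify $\zeta$
with $\zeta_k$, and set $\Gamma=\Gamma_{k-1}$ and $\Gamma'=\Gamma_k-\Gamma_{k-1}$.
\end{proof}

\begin{lemma}\label{lem:rows}
Let $R\in\R^{(p/2)\times m}$ be standard Gaussian and independent of $V$, and let $\tau$
be finitely valued with $H(\tau)\le Tp$. Let $S$ be a uniformly random set of $T$ rows,
independent of $(R,V,\tau)$. Let $\chi\in\{0,1\}^S$ be an arbitrary random vector, and
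let $g\in[-1,1]^S$ be a function of $(V,S,\chi)$. Then
\[
 \E\big\|\E[R_S^\top g\mid V,\tau,S,\chi]\big\|\le CT\sqrt L .
\]
\end{lemma}

\begin{proof}
The pair $\zeta=(S,\chi)$ takes at most $p^T$ values. Apply Lemma~\ref{lem:pin} with
$Y=\tau$, $H_0=Tp$ and $h_0=TL$. The left side is at most
$\E\|\Gamma_S^\top g\|+\E\|(\Gamma'_S)^\top g\|$. The second term is at most
$\sqrt T\sqrt{6TL}$.

For the first term, note that $S$ is independent of $\Gamma$. Indeed, it is independent
of $(R,V,\tau)$, and conditionally independent of $\Gamma$ given these variables.
Writing $\Gamma_s$ for row $s$, we have
\[
 \|\Gamma_S^\top g\|\le\sup_{\|\beta\|=1}\sum_{s\in S}|\ip{\Gamma_s}{\beta}| .
\]
Fix $\Gamma$. The right side is a convex function of $\sum_{s\in S}e_s$, so its
expectation does not decrease if the rows $s_1,\dots,s_T$ are sampled with replacement
\cite[Section~6]{Hoe}. Let $\epsilon_1,\dots,\epsilon_T$ be independent signs. By
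symmetrization and the contraction principle for the $1$-Lipschitz map $|\cdot|$
\cite[Lemma~6.3 and Theorem~4.12]{LT}, the expectation is at most
\[
 T\sup_{\|\beta\|=1}\E|\ip{\Gamma_{s_1}}{\beta}|
 +C\,\E\Big\|\sum_{k=1}^T\epsilon_k\Gamma_{s_k}\Big\|
 \le\frac{T\|\Gamma\|_\op}{\sqrt{p/2}}+C\sqrt{\frac{T}{p/2}}\,\|\Gamma\| .
\]
By Jensen's inequality, $\E\|\Gamma\|_\op\le\E\|R\|_\op\le2\sqrt{p/2}$. Also
$\E\|\Gamma\|\le\sqrt{6Tp}$. So the first term is at most $CT$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:two}}

We embed a vector $X$ of $p$ bits in Alice's matrix, in the direction $z$. Step~1 shows
that the conversation leaves $X$ almost uniform. Steps~2 and~3 deduce that a partial sum
of $U^\top X$ has a smooth distribution given the transcript. Step~4 converts this
smoothness into the claim. Steps 1--3 take place in experiment~$0$. Note that
$H(\tau)\le Tp$ by \eqref{two:ent}.

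\paragraph{Auxiliary variables.}
Put
\[
 Q^2=\frac{\delta}{\theta T},\qquad \nu^2=\frac{p}{6Q^2},\qquad
 \Delta=\frac{\|\varphi\|}{Q}.
\]
The hypotheses give $1+3Q^2\le p$, $\nu^2\ge T$ and $\Delta\le\delta\sqrt{m/L}$. Let $X$
be uniform on $\{0,1\}^p$ and independent of everything so far. Define
\[
 Z=M+\Xi,\qquad Z^\circ=Z-QXz^\top,\qquad K=(Z^\circ,\varphi).
\]
Write $E=E_\perp+(Ez)z^\top$. Since $p/Q^2=6\nu^2$, we may write
$\sqrt p\,Ez=Q(\omega_0+2\omega_1)$, where $\omega_0\sim N(0,2\nu^2I_m)$ and
$\omega_1\sim N(0,\nu^2I_m)$ are independent of each other and of
$(\cA,X,U,\Xi,\Xi',E_\perp)$. Then
\begin{equation}\label{bob}
 G=U^\top(Z^\circ+\Xi')+\sqrt p\,E_\perp+Q\,(U^\top X+\omega_0+2\omega_1)\,z^\top .
\end{equation}

\paragraph{Step 1: $X$ keeps its entropy.}
Let $\cV=(K,\tau,U,U^\top X+\omega_0,\omega_1)$. We claim that
\begin{equation}\label{entropy}
 H(X\mid\cV)\ge p\ln2-28\delta p .
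\end{equation}

Let $\zeta=\varphi\one_\cE$ and $\eta=(\Xi-\Xi')/2$. The matrix $\eta$ has independent
$N(0,1/2)$ entries and is independent of $(\cA,\Xi+\Xi',U,E)$. It is therefore
independent of $(M,M',Y,\zeta)$. Also $Z=(M+M')/2+\eta$. So the joint density
$\psi(Z;Y,\zeta)$ of $Z$ and the discrete pair $(Y,\zeta)$ is a Gaussian convolution,
and
\begin{equation}\label{score1}
 \nabla_Z\ln\psi=-2\,\E[\eta\mid Z,Y,\zeta].
\end{equation}
Regression on $Z$ gives $\eta=\lambda R+Z/(2p^2+2)$, where $\lambda^2\le1/2$ and $R$ is
standard Gaussian and independent of $Z$. Apply Lemma~\ref{lem:pin} with $V=Z$,
$H_0=Tp$ and $h_0=3L$. The triple $(R,Z,Y)$ is a function of $(\eta,M,M',Y)$, so
\eqref{two:spread} implies $\|\E[\one_\cE zz^\top\mid R,Z,Y]\|_\op\le\theta$. By
conditional independence, $\E[\one_\cE\|\Gamma z\|^2]\le6\theta Tp$. Since
$L\le\theta p$, we obtain
\[
 \E\big[\one_\cE\|\E[R\mid Z,Y,\zeta]\,z\|^2\big]\le12\theta Tp+36L\le48\theta Tp .
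\]
We also have $\E\|Z/(2p^2+2)\|^2\le1/4$. With \eqref{score1} this yields
\begin{equation}\label{fisher}
 \E\big[\one_\cE\|(\nabla_Z\ln\psi)\,z\|^2\big]\le200\,\theta Tp .
\end{equation}

Gross's inequality \cite{Gross} states that every $\Phi\ge0$ on $\{0,1\}^p$ satisfies
\[
 \E_x[\Phi\ln\Phi]-\E_x\Phi\,\ln\E_x\Phi\le\frac12\sum_{s=1}^p
 \E_x\Big(\sqrt{\Phi(x)}-\sqrt{\Phi(x\oplus e_s)}\Big)^2,
\]
where $x$ is uniform. Apply it to $\Phi(x)=\psi(Z^\circ+Qxz^\top;Y,\zeta)$ with
$\zeta\ne0$. This function is proportional to the law of $X$ given $(Z^\circ,Y,\zeta)$.
Let $D$ be the relative entropy of that law with respect to the uniform law. Integrate
over $Z^\circ$, and sum over $Y$ and over $\zeta\neq0$. The left side becomes
$\E[\one_\cE D]$. On the right we use, with $\Upsilon=Qe_sz^\top$,
\[
 \int\Big(\sqrt{\psi(\cdot+\Upsilon)}-\sqrt\psi\Big)^2
 \le\int\ip{\nabla\sqrt\psi}{\Upsilon}^2
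 =\frac14\int\psi\,\ip{\nabla\ln\psi}{\Upsilon}^2 .
\]
By \eqref{fisher}, $\E[\one_\cE D]\le25Q^2\theta Tp=25\delta p$. Consequently
\[
 H(X\mid K,Y)\ge H(X\mid K,Y,\one_\cE)\ge(1-\delta)p\ln2-25\delta p .
\]
Since $H(\tau\mid Y)\le\delta p$, it follows that $H(X\mid K,\tau)\ge p\ln2-27\delta p$.

It remains to add Bob's variables. Let
$\mathcal B=(U,U^\top X+\omega_0,\omega_1,\Xi',E_\perp)$. By \eqref{bob}, Bob's input is
a function of $(K,\mathcal B)$. Given $K$ and the earlier messages, each message is a
function of $\cA$ alone or of $\mathcal B$ alone. Conditioning on such a message cannot
increase the mutual information between $(\cA,X)$ and $\mathcal B$. Hence
\[
 I(X;\mathcal B\mid K,\tau)\le I(\cA,X;\mathcal B\mid K)
 =I(X;U^\top X+\omega_0\mid K,U)\le\frac m2\ln\Big(1+\frac{p}{2\nu^2}\Big).
\]
The right side equals $\frac m2\ln(1+3Q^2)\le\delta p$. This proves \eqref{entropy}.

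\paragraph{Step 2: a second copy of $X$.}
Order the $p$ coordinates at random, independently of everything else. Let $B$ be the
first half, $A$ the second half, and $S$ the last $T$ elements of $B$. Let $X'$ be a
conditionally independent copy of $X$ given $(\cV,A,S,X_{B\setminus S})$. Thus
$X'_{B\setminus S}=X_{B\setminus S}$, and
\begin{equation}\label{exch}
 (\cV,A,S,X')\quad\text{has the same law as}\quad(\cV,A,S,X).
\end{equation}
Put $g=X_S-X'_S$. We claim that
\begin{equation}\label{far}
 \Pp(\|g\|^2<T/4)\le C\delta .
\end{equation}

Let $\kappa_j$ be $\ln2$ minus the entropy of the $j$-th coordinate of $X$ in the random
order, given $\cV$, the order, and the earlier coordinates. By symmetry, and because
conditioning reduces entropy, $0\le\kappa_1\le\dots\le\kappa_p$. By \eqref{entropy} the
sum of these numbers is at most $28\delta p$, so $\kappa_j\le56\delta$ for $j\le p/2$.
Let $D'$ be the relative entropy of the law of $X_S$ given
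$(\cV,A,S,X_{B\setminus S})$ with respect to the uniform law. Then
$\E D'\le56\delta T$.

A Hamming ball of radius $T/4$ in $\{0,1\}^S$ has uniform measure at most $e^{-T/8}$. By
data processing, its measure under the conditional law of $X_S$ is at most
$8(D'+\ln2)/T$. Apply this to the ball around $X'_S$ and use $T\ge1/\delta$ to get
\eqref{far}.

\paragraph{Step 3: a partial sum is smooth.}
Let $\omega_2\sim N(0,\nu^2I_m)$ be independent of everything so far, and define
\[
 \Theta=(K,A,U_A,X_B),\qquad v=U_A^\top X_A+\omega_0+\omega_1,\qquad u=v+\omega_2 .
\]
Let $\gamma_r$ be the total variation distance between the laws of $(\Theta,\tau,u)$ and
$(\Theta,\tau,u-\Delta e_r)$. We claim that
\begin{equation}\label{smooth}
 \frac1m\sum_{r=1}^m\gamma_r\le C\delta .
\end{equation}

Since $\|g\|^2\le T\le\nu^2$, we may realize $\omega_2$ as
\[
 \omega_2=-\Omega_S^\top g+\sqrt{\nu^2-\|g\|^2}\,\omega_3,
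\]
where $\Omega\in\R^{B\times m}$ and $\omega_3\in\R^m$ are new independent standard
Gaussians. Put $\cW=(\Theta,\tau,S,X'_S)$, which determines $g$ and $\Delta$. We apply
Lemma~\ref{lem:rows} twice, indexing the rows in $B$ in increasing order.

First take $R=U_B$, $V=(\Theta,v)$ and $\chi=X'_S$. Here $R$ is independent of $V$, and
the position of $S$ within $B$ is uniform and independent of $(R,V,\tau)$. The pair
$(\cW,u)$ is a function of $(V,\tau,S,\chi)$ and the independent vector $\omega_2$.
Jensen's inequality gives
\begin{equation}\label{first}
 \E\big\|\E[U_S^\top g\mid\cW,u]\big\|\le CT\sqrt L .
\end{equation}

Next, observe that $v=(U^\top X+\omega_0)+\omega_1-U_B^\top X_B$. So $(\Theta,v)$ is a
function of $(\cV,A,X)$. Let $(\Theta',v')$ be the same function of $(\cV,A,X')$. Then
$v'=v+U_S^\top g$, and therefore
\[
 u=v'-(U_S+\Omega_S)^\top g+\sqrt{\nu^2-\|g\|^2}\,\omega_3 .
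\]
Take $R=(U_B-\Omega)/\sqrt2$, $V=(\Theta',v',U_B+\Omega)$ and $\chi=X_S$. The
independence hypotheses of Lemma~\ref{lem:rows} hold by \eqref{exch} and by the
independence of $U_B-\Omega$ and $U_B+\Omega$. By the last display, $(\cW,u)$ is a
function of $(V,\tau,S,\chi)$ and the independent vector $\omega_3$. Hence
\begin{equation}\label{second}
 \E\big\|\E[(U_S-\Omega_S)^\top g\mid\cW,u]\big\|\le CT\sqrt L .
\end{equation}

Let $\phi$ be the conditional density of $u$ given $\cW$. Since $\omega_2$ is
independent of $(\cW,v)$, we have
$\nabla\ln\phi(u)=-\nu^{-2}\,\E[\omega_2\mid\cW,u]$. On the other hand, Gaussian
regression gives $\E[\Omega_S^\top g\mid\cW,v,\omega_2]=-\nu^{-2}\|g\|^2\omega_2$.
Together these show that
\[
 \E[\Omega_S^\top g\mid\cW,u]=\|g\|^2\,\nabla\ln\phi(u).
\]
By \eqref{first}, \eqref{second} and the triangle inequality, this vector has expected
norm at most $CT\sqrt L$. Thus
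\[
 \E\big[\one\{\|g\|^2\ge T/4\}\,\|\nabla\ln\phi(u)\|\big]\le C\sqrt L .
\]
Given $\cW$, the total variation distance between $\phi$ and its translate by
$\Delta e_r$ is at most $\Delta\int|\partial_r\phi|$. Its average over $r$ is at most
$(\Delta/\sqrt m)\int\|\nabla\phi\|$. Use this bound when $\|g\|^2\ge T/4$, and the
bound $1$ otherwise. Since $\Delta/\sqrt m\le\delta/\sqrt L$, inequality \eqref{far}
now gives \eqref{smooth}.

\paragraph{Step 4: shifting Bob's side only.}
Rewrite \eqref{bob} as
\[
 G=U^\top(Z^\circ+\Xi')+\sqrt p\,E_\perp
   +Q\,\big(u+(\omega_1-\omega_2)+U_B^\top X_B\big)\,z^\top .
\]
Bob's input is thus a function of $(\Theta,u)$ and of
$(U_B,\Xi',E_\perp,\omega_1-\omega_2)$. Given $(\varphi,A)$, the latter variables are
independent of $(\cA,\Theta,u)$, because $u$ involves $\omega_1$ and $\omega_2$ only
through their sum. So the two inputs are independent given $(\Theta,u)$. Moreover,
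experiment $r$ is obtained by forming Bob's input with $u'=u+\Delta e_r$ in place
of~$u$.

The inputs that produce a given transcript $\tau$ form a rectangle. Fix $\Theta$. Let
$\alpha_\tau$ and $\beta_\tau$ be the probabilities of Alice's side and Bob's side of
that rectangle, conditional on the value $u$. Let $\alpha'_\tau$ and $\beta'_\tau$ be
the same probabilities conditional on the value $u'$. Each of $\alpha\beta$,
$\alpha\beta'$, $\alpha'\beta$ and $\alpha'\beta'$ is a probability distribution on
transcripts. Put $\kappa=\frac12\sum_\tau|\alpha_\tau\beta_\tau-\alpha'_\tau\beta'_\tau|$.

If $\phi_0$ is the density of $u$ given $\Theta$, then
\[
 \phi_0(u)\,\kappa\le\frac12\sum_\tau
 \big|\phi_0(u)\alpha_\tau\beta_\tau-\phi_0(u')\alpha'_\tau\beta'_\tau\big|
 +\frac12|\phi_0(u)-\phi_0(u')| .
\]
Integrating gives $\E\kappa\le2\gamma_r$. As in \cite{BJKS},
\[
 1-\kappa\le\sum_\tau\sqrt{\alpha_\tau\alpha'_\tau\beta_\tau\beta'_\tau}
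 \le\frac12\sum_\tau(\alpha_\tau+\alpha'_\tau)\sqrt{\beta_\tau\beta'_\tau}
 \le\frac12\sum_\tau\alpha_\tau\sqrt{\beta_\tau\beta'_\tau}+\frac12 .
\]
Hence $\sum_\tau\alpha_\tau(\sqrt{\beta_\tau}-\sqrt{\beta'_\tau})^2\le4\kappa$. By the
Cauchy--Schwarz inequality,
$\frac12\sum_\tau\alpha_\tau|\beta_\tau-\beta'_\tau|\le2\sqrt\kappa$.

Given $(\cA,\Theta,u)$, a transcript $\tau$ consistent with $\cA$ has probability
$\beta_\tau$ in experiment $0$ and $\beta'_\tau$ in experiment $r$. Therefore
\[
 D_r\le\E\Big[\frac12\sum_\tau\alpha_\tau|\beta_\tau-\beta'_\tau|\Big]
 \le2\sqrt{2\gamma_r}.
\]
Averaging over $r$ and using \eqref{smooth} completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:fresh}}

All probabilities in this proof are conditional on $F_i$, which is independent of $\pi$
and $h$. Call a label in layer $k$ \emph{light} if at most $2T^2/\delta$ labels of
earlier layers lead to it under iteration of $\pi$. Given the chain, a trajectory that
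is off the chain joins it at each step with probability $1/N$. So in expectation at most
$T$ labels of each earlier layer lead to $a_k$. By Markov's inequality, $a_k$ is light
with probability at least $1-\delta/2$.

Fix $t$ and $j<k$, and let $\cG$ be the event that $a_k$ is light and lies in $\cL_t$.
Under $\Pp_j$ the plant of $a_j$ is switched off. So $\pi(a_j)$ is uniform, and it is
independent of $(M,M_i,\Pi_t)$ and the successors in later layers taken together. Given
those variables, at most $2\ell T^2/\delta$ values of $\pi(a_j)$ make $\cG$ occur. Thus
\[
 \Pp_j(\cG)\le\frac{2\ell T^2}{\delta N}.
\]

Now take a configuration in $\cH_k$ and change $h(a_j)$ from $1$ to $0$. This map is
injective, takes values in $\cH_j$, leaves $\pi$ unchanged, and multiplies the
probability of the configuration by $q/(1-q)\ge q$. The product formula \eqref{product}
remains valid when we also condition on $M_i$, and this affects only the factor of node
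$i$. Switching off $a_j$ changes only the factor of node $\iota(a_j)\ne i$, from
$b_j^1(t)$ to $b_j^0(t)$. Hence
\[
 \Pp\big(\cH_k\cap\cG\cap\{\text{pointer $j$ is not exposed at $t$}\}\big)
 \le\frac2q\,\Pp(\cH_j\cap\cG).
\]
We have $\Pp(\cH_k)\ge q(1-q)^T\ge q/2$ and $\Pp(\cH_j)\le q$. So the
$\Pp_k$-probability of the event on the left is at most $(4/q)\,\Pp_j(\cG)$. Summing
over the at most $T^2$ pairs $(j,t)$, we bound the probability in the lemma by
\[
 \frac\delta2+T^2\cdot\frac{4T}{\delta}\cdot\frac{2\ell T^2}{\delta N}\le\delta .
\]
This proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:epoch}}

Let $\Pp_k^+$ be $\Pp$ conditioned on $h(a_1)=\dots=h(a_k)=1$. It differs from $\Pp_k$
only in that the plant of $a_k$ is switched on. Let
\[
 \cF=\{\sigma_k\le\bar t\text{ and pointer $k$ is exposed at }\sigma_k\}.
\]
The event in the lemma is contained in $\cF$. The law $\Pp_T$ is $\Pp_k^+$ conditioned
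on an event of probability at least $1-\delta$. It therefore suffices to prove that
$\Pp_k^+(\cF)\le C\sqrt\delta$.

Whether $\cF\cap\{\sigma_k=t\}$ occurs is determined by $M$, $\Pi_t$ and the
configuration apart from $h(a_k)$. By \eqref{product} and the definition of exposure,
$\Pp_k^+(\cF)\ge2\,\Pp_k(\cF)$. Equivalently,
\begin{equation}\label{double}
 \Pp_k^+(\cF)\le2\big(\Pp_k^+(\cF)-\Pp_k(\cF)\big).
\end{equation}
We bound the difference by Lemma~\ref{lem:two}.

\paragraph{The two-party protocol.}
Condition on $\iota(a_k)=i$ and $r(a_k)=r$. Bob is node $i$, which holds no other label.
Alice's input $\cA$ consists of $M$, the data of the other nodes, and the configuration
apart from $h(a_k)$, $\iota(a_k)$ and $r(a_k)$. Put
$\varphi=\Lambda(z_{a_k}-z_{a_{k+1}})$ and $M'=M_i$. Then $\Pp_k$ gives experiment $0$,
and $\Pp_k^+$ gives experiment $r$.

Alice simulates the coordinator and all nodes except $i$. She can tell whether a pointer
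$j<k$ is exposed, and she sends a stop symbol at the end of epoch
$\min(\sigma_k,\bar t)$. This protocol does not depend on $r$. Let $\tau$ be its
transcript. Let $Y$ consist of the number $\sigma_k-1$ and the bits on Bob's link during
the first $\sigma_k-1$ epochs. For fixed $i$ and $r$, both $Y$ and $\cF$ are determined
by $(\cA,\tau)$.

\paragraph{Condition \eqref{two:ent}.}
In experiment $0$, let $s_i$ be the expected number of steps on Bob's link in the whole
run. Let $s_i'$ be the expected number in epoch $\sigma_k$, counted as zero if
$\sigma_k>\bar t$. A sequence of $s$ pairs of bits has a prefix-free encoding with
$3s+1$ bits. Hence
\[
 H(Y)\le\ln T+3s_i+1,\qquad H(\tau\mid Y)\le3s_i'+1 .
\]
Under $\Pp_k$, neither the run nor $\sigma_k$ depends on $\iota(a_k)$. Given all other
random choices, $\iota(a_k)$ is uniform on a set of at least $n-1-TN\ge n/2$ nodes. So
the averages of $s_i'$ and $s_i$ over $i$ are at most $2J/n\le\delta^2p/5$ and
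$2\bar tJ/n\le\delta^2Tp/20$. By Markov's inequality, all but a $2\delta$ fraction of
the nodes $i$ satisfy $s_i'\le\delta p/5$ and $s_i\le\delta Tp/20$. For these nodes
\eqref{two:ent} holds.

\paragraph{Condition \eqref{two:spread}.}
In experiment $0$, consider the labels whose conditional probability of being $a_k$,
given $(M,M_i,Y)$, exceeds $1/\ell$. There are fewer than $\ell$ of them. Let $\cE$ be
the event that $a_k$ is not among them. When $\sigma_k-1=t$, this list is a function of
$(M,M_i,\Pi_t)$, and $a_k$ is fresh at $t$. The joint law of $\cA$ and the matrices of
node $i$ is the same in experiment $0$ as under $\Pp_k(\,\cdot\mid F_i)$. So
Lemma~\ref{lem:fresh} gives $\Pp(\cE)\ge1-\delta$.

Consider weights $0\le\mu_a\le1/\ell$ with $\sum_a\mu_a\le1$. They form a convex
combination of vectors $\one_S/\ell$ with $|S|\le\ell$, so Assumption~\ref{as:code}
gives $\|\sum_a\mu_az_az_a^\top\|_\op\le C_0L/\ell$. This applies to
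$\mu_a=\Pp(a_k=a,\ \cE\mid M,M_i,Y)$. It also applies to the conditional law of
$a_{k+1}$, which in experiment $0$ is uniform on $N\ge\ell$ labels. Since
$\|z_{a_k}-z_{a_{k+1}}\|\ge1$, we have
\[
 zz^\top\preceq2z_{a_k}z_{a_k}^\top+2z_{a_{k+1}}z_{a_{k+1}}^\top .
\]
We may therefore take $\theta=4C_0L/\ell\ge L/p$. Finally, $m\ge\delta p/(2L)$, so for
small enough $\delta$,
\[
 \frac{\delta^3m}{\theta TL}\ge\frac{\delta^4p\,\ell}{8C_0TL^3}
 \ge\frac{pT^3L}{8C_0\delta}\ge4\Lambda^2\ge\|\varphi\|^2 .
\]

Lemma~\ref{lem:two} thus applies to all but a $2\delta$ fraction of the nodes $i$. The
pair $(\iota(a_k),r(a_k))$ is uniform under both laws. Averaging over it gives
$\Pp_k^+(\cF)-\Pp_k(\cF)\le C\sqrt\delta+2\delta$, and \eqref{double} completes the
proof. \qed

\subsection{Proof of Lemma~\ref{lem:chain}}

Suppose that $\sigma_T\le\bar t$. Then at most $\bar t\le T/4$ of the $T-2$ indices
$k\in\{2,\dots,T-1\}$ satisfy $\sigma_{k+1}>\sigma_k$. So the event of
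Lemma~\ref{lem:epoch} occurs for at least $T/2$ indices. By Markov's inequality,
$\Pp_T(\sigma_T\le\bar t)\le2C\sqrt\delta$.

If $\sigma_T>\bar t$, then $a_T$ is fresh at $\bar t$. The number of nodes that hold no
label is deterministic, and the events $F_i$ are equally likely. Hence $\Pp_T$ is the
average of the laws $\Pp_T(\,\cdot\mid F_i)$ over $i\ge2$. Lemma~\ref{lem:fresh} with
$k=T$ now gives $\Pp_T(\sigma_T>\bar t,\ a_T\in\cL)\le\delta$. Altogether,
$\Pp_T(a_T\in\cL)\le2C\sqrt\delta+\delta\le1/2$ when $\delta$ is small enough. \qed

\end{document}
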